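\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[parfill]{parskip}
\calclayout

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{dfn}{Definition}
\newtheorem{rk}{Remark}

\newcommand\g{\mathfrak{g}}
\newcommand\h{\mathfrak{h}}
\newcommand\m{\mathfrak{m}}
\newcommand\so{\mathfrak{so}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\ad{\operatorname{ad}}
\newcommand\tr{\operatorname{tr}}
\newcommand\bn{\bar\nabla}
\newcommand\al{\alpha}
\newcommand\be{\beta}
\newcommand\ga{\gamma}
\newcommand\de{\delta}
\newcommand\la{\lambda}

\begin{document}

\title[Homogeneous Spaces with Harmonic Curvature]{Homogeneous Spaces with Harmonic Curvature\\ are Ricci-Parallel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
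We prove that a homogeneous Riemannian manifold with harmonic curvature has parallel Ricci tensor, which settles a conjecture going back to Tricerri and Vanhecke. The proof is local and uses only that the Ricci eigenvalues are constant. More generally, a Codazzi tensor with constant eigenvalues is parallel whenever the Cotton tensor of the metric vanishes. With no assumption on the curvature, we classify the Codazzi tensors with three constant eigenvalues: up to trivial factors, they live on $\Z_2\times\Z_2$-symmetric spaces of compact type.
\end{abstract}

\section{Introduction and main results}\label{S1}

A \emph{Codazzi tensor} on a Riemannian manifold $(M,g)$ is a field $b$ of self-adjoint endomorphisms of $TM$ for which the trilinear form $P(X,Y,Z)=g((\nabla_Xb)Y,Z)$ is totally symmetric. The metric has \emph{harmonic curvature} if its curvature tensor $R$ is divergence-free, that is, if the Levi-Civita connection satisfies the Yang--Mills equation. By the second Bianchi identity this happens exactly when $\Ric$ is a Codazzi tensor.

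The class of metrics with harmonic curvature includes local products of Einstein metrics, conformally flat metrics of constant scalar curvature, and certain warped products, see \cite{Gr,De} and \cite[Chapter 16]{B}. The last two families contain compact examples with $\nabla\Ric\neq0$, but none of these is homogeneous. It has been conjectured that \emph{every homogeneous Riemannian manifold with harmonic curvature has parallel Ricci tensor}. The conjecture goes back to the work of Tricerri and Vanhecke on curvature homogeneous spaces \cite{TV}; see \cite{AB,DT} for recent accounts.

To our knowledge, only special cases have been established. The statement holds for compact spaces of non-negative sectional curvature \cite{BE}, for conformally flat spaces \cite{T}, and in dimension four \cite{PS}. D'Atri \cite{DA} described left-invariant Codazzi tensors through the Lie bracket. Building on this, Aberaouze and Boucetta \cite{AB} proved the conjecture for left-invariant metrics on solvable Lie groups and on Lie groups of dimension at most six. Derdzinski and Terek \cite{DT} extended D'Atri's description to reductive homogeneous spaces and showed that invariant Codazzi tensors on naturally reductive spaces are parallel.

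We prove the conjecture in all dimensions. Neither a group action nor completeness is needed.

\begin{theorem}\label{ThA}
Let $(M,g)$ be a connected Riemannian manifold with harmonic curvature. If the eigenvalues of $\Ric$ are constant, then $\nabla\Ric=0$ and $M$ is locally a product of Einstein manifolds. In particular, this holds if $M$ is locally homogeneous or curvature homogeneous.
\end{theorem}

This is a case of an estimate for arbitrary Codazzi tensors. Let $n=\dim M\ge3$, let $s$ be the scalar curvature, and denote the Cotton tensor by
\[
C(X,Y,Z)=(\nabla_XL)(Y,Z)-(\nabla_YL)(X,Z),\qquad L=\Ric-\tfrac{s}{2(n-1)}\,g .
\]
It vanishes for metrics with harmonic curvature and for conformally flat metrics. For $n\ge4$ it is a nonzero multiple of the divergence of the Weyl tensor.

\begin{theorem}\label{ThB}
Let $b$ be a Codazzi tensor with constant eigenvalues on a connected Riemannian manifold of dimension $n\ge3$. Then at every point
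\[
|\nabla b|^3\le c\,|C|,
\]
where $c$ depends only on the eigenvalues of $b$ and their multiplicities. In particular, $b$ is parallel if $C=0$.
\end{theorem}

Our method has a parallel in the work of Kruglikov and Winther on the symmetry gap for quaternion-Hermitian structures \cite{KW}. They split the Lie bracket on the tangent space of a homogeneous space into a horizontal and a vertical part. Weights of the isotropy representation exclude most components, and the Jacobi identity constrains the others. When the horizontal part is excluded altogether, the space is locally symmetric.

In our problem the isotropy may be trivial, and its counterpart is the group of sign changes on the eigenspaces of $b$. The curvature is invariant under this group by a theorem of Derdzi\'nski and Shen \cite{DS}, and the Bianchi identities take over the role of the Jacobi identity. The new step is Proposition \ref{squares}: the divergence of the curvature, paired with a rescaled horizontal bracket, is a sum of squares. An argument of Cartan from the theory of isoparametric hypersurfaces \cite{C1} then shows that this sum vanishes only if the bracket does. Theorems \ref{ThA} and \ref{ThB} are proved in Section \ref{S3}, after the preparations of Section \ref{S2}.

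If the curvature is unrestricted, the horizontal bracket can survive. This requires at least three eigenvalues, and for exactly three we reconstruct all solutions. Let
\[
\g=\h\oplus\m_1\oplus\m_2\oplus\m_3
\]
be a compact semisimple Lie algebra with a $\Z_2\times\Z_2$-grading. Thus $\h$ is a subalgebra, $[\h,\m_i]\subset\m_i$, $[\m_i,\m_i]\subset\h$ and $[\m_i,\m_j]\subset\m_k$ for $\{i,j,k\}=\{1,2,3\}$. Let $Q$ be an $\ad$-invariant inner product on $\g$ for which the summands are orthogonal. Let $G$ be the simply connected group of $\g$ and $H$ the connected subgroup of $\h$. It is closed, being the identity component of the fixed group of two involutions. Three distinct real numbers $\la_1,\la_2,\la_3$ define invariant tensors on $G/H$ by
\begin{equation}\label{model}
g=(\la_2-\la_3)^2Q|_{\m_1}+(\la_3-\la_1)^2Q|_{\m_2}+(\la_1-\la_2)^2Q|_{\m_3},\qquad b|_{\m_i}=\la_i .
\end{equation}

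\begin{theorem}\label{ThC}
Let $b$ be a Codazzi tensor on a connected manifold $(M,g)$ whose eigenvalues are three distinct constants $\la_1,\la_2,\la_3$. Then $(M,g,b)$ is locally a product
\[
M_1\times M_2\times M_3\times G/H,
\]
where $M_i$ is a Riemannian manifold on which $b=\la_i$, and $G/H$ carries the structure \eqref{model}. Any factor may be a point. The decomposition is global if $M$ is complete and simply connected. Conversely, on every such product $b$ is a Codazzi tensor, and it is parallel if and only if $[\m_i,\m_j]=0$ for all $i\ne j$.
\end{theorem}

This is an intrinsic counterpart of Cartan's classification of isoparametric hypersurfaces with three principal curvatures \cite{C2}. It is proved in Section \ref{S4}.

\section{Brackets of a Codazzi tensor}\label{S2}

From now on $b$ is a Codazzi tensor with constant eigenvalues, and $\langle\,,\rangle=g$. The letters $\al,\be,\ga,\de$ stand for eigenvalues of $b$, and $TM=\bigoplus V_\al$ is the decomposition into eigenbundles. Eigenvectors are extended to local sections of their eigenbundles whenever they are differentiated. A sum over $e\in V_\al$ is a sum over an orthonormal basis of $V_\al$.

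Our conventions are $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$, $R(X,Y,Z,W)=\langle R(X,Y)Z,W\rangle$ and $\Ric(Y,Z)=\sum_eR(e,Y,Z,e)$.

\subsection{The horizontal bracket}\label{S21}

Let $\bn$ be the metric connection obtained by projecting $\nabla$ to each eigenbundle, and write $\nabla_X=\bn_X+A_X$.

\begin{dfn}
The \emph{horizontal bracket} $B_\m$ is minus the torsion of $\bn$, so that $B_\m(X,Y)=A_XY-A_YX$. The \emph{vertical bracket} $B_\h$ is minus the curvature of $\bn$.
\end{dfn}

If $\bn$ is the canonical connection of a reductive homogeneous space with Lie algebra $\h\oplus\m$, these are the two parts of the Lie bracket on $\m$, as in \cite{KW}. The Bianchi identities then express the Jacobi identity for three arguments from $\m$. In general the brackets vary from point to point, but the Bianchi identities remain available.

For invariant tensors, the following description is that of \cite{DA,DT}.

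\begin{prop}\label{horizontal}
The form $P$ vanishes if two of its arguments lie in the same eigenspace. For $X\in V_\al$, $Y\in V_\be$, $Z\in V_\ga$ with $\al,\be,\ga$ distinct, we have
\begin{equation}\label{conn}
\langle\nabla_XY,Z\rangle=\langle A_XY,Z\rangle=\frac{P(X,Y,Z)}{\be-\ga}
\end{equation}
and
\begin{equation}\label{sigma}
\langle B_\m(X,Y),Z\rangle=(\al-\be)^2\sigma(X,Y,Z),\qquad
\sigma=-\frac{P}{(\al-\be)(\be-\ga)(\ga-\al)} .
\end{equation}
All other components of $A$ and $B_\m$ vanish, and $\sigma$, extended by zero, is a $3$-form. In particular, $b$ is parallel if and only if $B_\m=0$.
\end{prop}

\begin{proof}
Differentiating $bY=\be Y$ gives $P(X,Y,Z)=(\be-\ga)\langle\nabla_XY,Z\rangle$ for every $X$. This is zero for $\be=\ga$, and the symmetry of $P$ gives the first claim. The statements about $A$ follow. Formula \eqref{sigma} follows from
\[
\frac1{\be-\ga}-\frac1{\al-\ga}=-\frac{(\al-\be)^2}{(\al-\be)(\be-\ga)(\ga-\al)} .
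\]
Finally, $\sigma$ is skew because its numerator is symmetric and its denominator is alternating.
\end{proof}

\subsection{Weights of the curvature}\label{S22}

For $Z\in V_\ga$ and $W\in V_\de$ the Ricci identity for $b$ reads
\begin{equation}\label{ricci}
(\nabla_XP)(Y,Z,W)-(\nabla_YP)(X,Z,W)=(\ga-\de)R(X,Y,Z,W).
\end{equation}
It implies the selection rule of Derdzi\'nski and Shen \cite{DS}, which will serve us in place of Schur's lemma. We include the proof for completeness.

\begin{prop}\label{selection}
Let $X\in V_\al$, $Y\in V_\be$, $Z\in V_\ga$, $W\in V_\de$. Then $R(X,Y,Z,W)=0$ unless $(\ga,\de)=(\al,\be)$ or $(\ga,\de)=(\be,\al)$.
\end{prop}

\begin{proof}
Put $R_1=R(X,Y,Z,W)$, $R_2=R(Y,Z,X,W)$ and $R_3=R(Z,X,Y,W)$. The first Bianchi identity says $R_1+R_2+R_3=0$. The cyclic sum over $X,Y,Z$ of the left side of \eqref{ricci} vanishes since $P$ is symmetric. Hence $\ga R_1+\al R_2+\be R_3=0$.

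Replacing $(X,Y,Z,W)$ by $(Y,X,W,Z)$ or by $(Z,W,X,Y)$ does not change any $R_i$. So we also have $\de R_1+\be R_2+\al R_3=0$ and $\al R_1+\ga R_2+\de R_3=0$. Eliminating $R_3$, we get
\begin{align*}
(\ga-\be)R_1+(\al-\be)R_2&=0,\\
(\de-\al)R_1-(\al-\be)R_2&=0,\\
(\al-\de)R_1+(\ga-\de)R_2&=0 .
\end{align*}
Suppose $R_1\neq0$. The first two equations give $\ga+\de=\al+\be$. The determinant of the first and third equations then equals $2(\ga-\be)(\ga-\al)$, and it must vanish.
\end{proof}

Thus $R$ is invariant under changing the sign of any one eigenspace. Apart from the components inside a single eigenspace, it consists of the \emph{mixed curvatures}
\[
K_{\al\be}(X,X';Y,Y')=R(X,Y,Y',X'),\qquad X,X'\in V_\al,\quad Y,Y'\in V_\be,\quad\al\ne\be .
\]

\subsection{The mixed curvatures}\label{S23}

These tensors are determined by the horizontal bracket. For distinct $\al,\be,\ga$, with arguments as above, let
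\[
S^\ga_{\al\be}(X,X';Y,Y')=\sum_{Z\in V_\ga}\bigl(P(X,Y,Z)P(X',Y',Z)+P(X',Y,Z)P(X,Y',Z)\bigr).
\]
For an isoparametric hypersurface the next formula underlies Cartan's identity \cite{C1}.

\begin{prop}\label{mixed}
For $\al\neq\be$ we have
\begin{equation}\label{K}
K_{\al\be}=\sum_{\ga\ne\al,\be}\frac{S^\ga_{\al\be}}{(\ga-\al)(\ga-\be)} .
\end{equation}
In particular, $K_{\al\be}$ is symmetric in $X,X'$ and in $Y,Y'$.
\end{prop}

\begin{proof}
The form $P(X,X',\cdot)$ vanishes identically for sections $X,X'$ of $V_\al$. Differentiating this and using Proposition \ref{horizontal}, we obtain
\[
(\nabla_YP)(X,X',Y')=-P(\nabla_YX,X',Y')-P(X,\nabla_YX',Y')=-\sum_{\ga\ne\al,\be}\frac{S^\ga_{\al\be}}{\al-\ga}.
\]
In the same way,
\[
(\nabla_XP)(Y,Y',X')=-\sum_{\ga\ne\al,\be}\frac{S^\ga_{\al\be}}{\be-\ga}.
\]
By \eqref{ricci}, the second expression minus the first equals $(\be-\al)R(X,Y,Y',X')$. Division by $\be-\al$ gives \eqref{K}.
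\end{proof}

\section{Harmonic curvature and vanishing of the bracket}\label{S3}

We now use the second Bianchi identity, in its contracted form
\begin{equation}\label{D}
D(X,Y,Z):=\sum_e(\nabla_eR)(X,Y,Z,e)=(\nabla_X\Ric)(Y,Z)-(\nabla_Y\Ric)(X,Z).
\end{equation}
Harmonic curvature means $D=0$. Note that $D(X,Y,Z)=C(X,Y,Z)$ whenever $X,Y,Z$ are mutually orthogonal.

\subsection{The divergence on three eigenspaces}\label{S31}

Fix distinct $\al,\be,\ga$ and vectors $X\in V_\al$, $Y\in V_\be$, $Z\in V_\ga$. Each of the three mixed curvatures acts on the corresponding pair of arguments of $P$, and we put
\begin{align*}
T_{\al\be}&=\sum_{e\in V_\al,\,f\in V_\be}K_{\al\be}(X,e;Y,f)\,P(e,f,Z),\\
T_{\al\ga}&=\sum_{e\in V_\al,\,f\in V_\ga}K_{\al\ga}(X,e;Z,f)\,P(e,Y,f),\\
T_{\be\ga}&=\sum_{e\in V_\be,\,f\in V_\ga}K_{\be\ga}(Y,e;Z,f)\,P(X,e,f).
\end{align*}

\begin{prop}\label{divergence}
With this notation,
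\begin{equation}\label{div}
\frac{D(X,Y,Z)}{\al-\be}=\frac{T_{\al\be}}{(\ga-\al)(\ga-\be)}+\frac{T_{\al\ga}}{(\be-\al)(\be-\ga)}+\frac{T_{\be\ga}}{(\al-\be)(\al-\ga)} .
\end{equation}
\end{prop}

\begin{proof}
By Proposition \ref{selection}, $R(X,Y,Z,\cdot)$ vanishes identically. Therefore
\[
D(X,Y,Z)=-\sum_e\bigl(R(\nabla_eX,Y,Z,e)+R(X,\nabla_eY,Z,e)+R(X,Y,\nabla_eZ,e)\bigr).
\]
Let $e$ run over an orthonormal basis of eigenvectors, and expand $\nabla_eX$, $\nabla_eY$, $\nabla_eZ$ in the same basis, with running element $f$. Proposition \ref{selection} leaves only the four positions of $(e,f)$ listed in Table \ref{terms}. The coefficient of $f$ is given by \eqref{conn}, and the curvature factor is rewritten using the symmetries from Proposition \ref{mixed}.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{l|l|l|l|l}
Derivative & $(e,f)$ & Coefficient of $f$ & Curvature factor & Term in $D$\\
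\hline
$\nabla_eX$ & $V_\be\times V_\ga$ & $\frac{P(X,e,f)}{\al-\ga}$ & $-K_{\be\ga}(Y,e;Z,f)$ & $\frac{T_{\be\ga}}{\al-\ga}$\\
$\nabla_eY$ & $V_\al\times V_\ga$ & $\frac{P(e,Y,f)}{\be-\ga}$ & $K_{\al\ga}(X,e;Z,f)$ & $-\frac{T_{\al\ga}}{\be-\ga}$\\
$\nabla_eZ$ & $V_\al\times V_\be$ & $\frac{P(e,f,Z)}{\ga-\be}$ & $K_{\al\be}(X,e;Y,f)$ & $\frac{T_{\al\be}}{\be-\ga}$\\
$\nabla_eZ$ & $V_\be\times V_\al$ & $\frac{P(f,e,Z)}{\ga-\al}$ & $-K_{\al\be}(X,f;Y,e)$ & $-\frac{T_{\al\be}}{\al-\ga}$
\end{tabular}
\vspace{0.3cm}
\caption{The terms allowed by the selection rule.}\label{terms}
\end{table}

The sum of the last column is
\[
\frac{T_{\be\ga}}{\al-\ga}-\frac{T_{\al\ga}}{\be-\ga}+\frac{(\al-\be)\,T_{\al\be}}{(\al-\ga)(\be-\ga)},
\]
which is $\al-\be$ times the right side of \eqref{div}.
\end{proof}

Neither the curvature inside an eigenspace nor any derivative of $P$ occurs in \eqref{div}. In view of \eqref{K}, these components of $D$ are cubic polynomials in the horizontal bracket.

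\subsection{A sum of squares}\label{S32}

The denominators in \eqref{div} are the same as those in \eqref{K}. This leads to the main identity.

\begin{prop}\label{squares}
At every point of $M$,
\begin{equation}\label{main}
\sum_{\al<\be<\ga}\ \sum_{X\in V_\al,\,Y\in V_\be,\,Z\in V_\ga}\frac{D(X,Y,Z)\,P(X,Y,Z)}{\al-\be}
=\frac12\sum_{\al<\be}|K_{\al\be}|^2 .
\end{equation}
\end{prop}

\begin{proof}
Multiply \eqref{div} by $P(X,Y,Z)$ and sum over the bases. Since $K_{\al\be}$ is symmetric in its first two arguments,
\[
\sum_{X,Y,Z}T_{\al\be}\,P(X,Y,Z)=\sum_{X,e,Y,f,Z}K_{\al\be}(X,e;Y,f)\,P(X,Y,Z)P(e,f,Z)=\tfrac12\langle K_{\al\be},S^\ga_{\al\be}\rangle .
\]
The other two terms are treated in the same way. Now sum over all triples of eigenvalues. Each unordered pair of eigenvalues occurs exactly once with each third eigenvalue. So the left side of \eqref{main} equals
\[
\frac12\sum_{\al<\be}\Bigl\langle K_{\al\be},\ \sum_{\ga\ne\al,\be}\frac{S^\ga_{\al\be}}{(\ga-\al)(\ga-\be)}\Bigr\rangle ,
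\]
and the inner sum is $K_{\al\be}$ by \eqref{K}.
\end{proof}

Fix a point of $M$. Let $\mathcal P$ be the space of symmetric trilinear forms on $\bigoplus V_\al$ that vanish whenever two arguments lie in the same summand. Formula \eqref{K} defines tensors $K_{\al\be}$ for every $P\in\mathcal P$, so $q(P)=\sum_{\al<\be}|K_{\al\be}|^2$ is a quartic form on $\mathcal P$. The choice of eigenvalues in the next proof is Cartan's \cite{C1}.

\begin{lem}\label{positive}
We have $q(P)>0$ for all nonzero $P\in\mathcal P$.
\end{lem}

\begin{proof}
Denote by $P_{\al\be\ga}$ the restriction of $P$ to $V_\al\times V_\be\times V_\ga$. Choose $\al$ that occurs in some nonzero component. Among all $\be$ for which some $P_{\al\be\ga}$ is nonzero, choose one nearest to $\al$. If $P_{\al\be\ga}\neq0$, then $\ga$ does not lie between $\al$ and $\be$, so $(\ga-\al)(\ga-\be)>0$. Consequently
\[
\sum_{X\in V_\al,\,Y\in V_\be}K_{\al\be}(X,X;Y,Y)=\sum_{\ga\ne\al,\be}\frac{2\,|P_{\al\be\ga}|^2}{(\ga-\al)(\ga-\be)}>0,
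\]
and $K_{\al\be}\ne0$.
\end{proof}

\subsection{Proofs of the first two theorems}\label{S33}

\begin{proof}[Proof of Theorem \ref{ThB}]
If $b$ has at most two eigenvalues, then $P=0$ by Proposition \ref{horizontal}. Otherwise, Lemma \ref{positive} and compactness of the unit sphere of $\mathcal P$ give $q(P)\ge c_1|P|^4$ with $c_1>0$. The arguments of $D$ in \eqref{main} are mutually orthogonal, so $D$ can be replaced there by $C$. The Cauchy--Schwarz inequality then gives $q(P)\le c_2|C|\,|P|$. Both constants depend only on the eigenvalues and their multiplicities. Since $|P|=|\nabla b|$, the estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThA}]
By \eqref{D}, $b=\Ric$ is a Codazzi tensor and $D=0$. Hence $q(P)=0$ by \eqref{main}, and $\nabla\Ric=P=0$ by Lemma \ref{positive}. The eigenbundles of $\Ric$ are then parallel, and the de Rham theorem splits $M$ locally into Einstein factors.

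On a curvature homogeneous manifold, and in particular on a locally homogeneous one, the curvature tensors at any two points correspond under a linear isometry. So the Ricci eigenvalues are constant.
\end{proof}

\begin{rk}\rm
Identity \eqref{main} can be read as a concavity property. By Proposition \ref{selection}, $\Ric$ preserves the eigenspaces of $b$. Suppose that $\Ric=\varphi(b)$ for a function $\varphi$ of one variable. Then \eqref{conn} and \eqref{D} give
\[
D(X,Y,Z)=-(\al-\be)\,\varphi[\al,\be,\ga]\,P(X,Y,Z),
\]
where $\varphi[\al,\be,\ga]$ is the second divided difference. Hence
\[
\sum_{\al<\be<\ga}\varphi[\al,\be,\ga]\,|P_{\al\be\ga}|^2=-\tfrac12\,q(P),
\]
and $b$ is parallel whenever $\varphi$ is convex.

As a check, let $b$ be the shape operator of Cartan's minimal hypersurface in $S^4$. Its eigenvalues are $-\sqrt3,0,\sqrt3$, and $\varphi(t)=2-t^2$. The mixed curvatures are $1,1,-2$, and \eqref{K} gives $|P_{\al\be\ga}|^2=3$. Both sides of the last identity equal $-3$.
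\end{rk}

\begin{rk}\rm
The implication $C=0\Rightarrow\nabla b=0$ also holds in Lorentzian signature, provided that $b$ is diagonalizable with constant eigenvalues and one eigenspace is a timelike line. Indeed, Propositions \ref{horizontal}--\ref{squares} remain valid when the sums over bases are read as metric contractions. Each $|K_{\al\be}|^2$ is still a sum of squares, because $V_\al$ and $V_\be$ are definite and each enters twice. In Lemma \ref{positive} one takes for $\al$ the timelike eigenvalue if it occurs in $P$. In either case every $V_\ga$ that contributes to the final sum is spacelike, so all its terms have the same sign.
\end{rk}

\section{Reconstruction of the three-eigenvalue models}\label{S4}

In this section $b$ has three eigenvalues, and nothing is assumed about the curvature. We first verify the models \eqref{model}. Then we show that both brackets are parallel once the trivial factors are removed, and we identify the Lie algebra that they define.

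\subsection{The models}\label{S41}

\begin{prop}\label{models}
The tensor $b$ in \eqref{model} is a Codazzi tensor. It is parallel if and only if $[\m_i,\m_j]=0$ for all $i\neq j$.
\end{prop}

\begin{proof}
Put $\m=\m_1\oplus\m_2\oplus\m_3$. The Levi-Civita connection differs from the canonical connection of $G/H$ by the tensor $\Lambda$ given by
\[
2\langle\Lambda_XY,Z\rangle=\langle[X,Y]_\m,Z\rangle-\langle[Y,Z]_\m,X\rangle+\langle[Z,X]_\m,Y\rangle ,
\]
see \cite[Chapter X]{KN}, and $\nabla_Xb=[\Lambda_X,b]$. By the grading, the right side vanishes if two arguments lie in the same $\m_i$. For eigenvectors $X,Y,Z$ with distinct eigenvalues $\al,\be,\ga$ it equals
\[
\bigl((\al-\be)^2-(\be-\ga)^2+(\ga-\al)^2\bigr)Q([X,Y],Z)=2(\al-\be)(\al-\ga)\,Q([X,Y],Z).
\]
Thus $P(X,Y,Z)=(\al-\be)(\al-\ga)(\be-\ga)\,Q([X,Y],Z)$. This is a product of two alternating expressions, so it is symmetric. It vanishes identically exactly when all $[\m_i,\m_j]$ with $i\ne j$ do.
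\end{proof}

The $\Z_2\times\Z_2$-gradings of simple Lie algebras were classified by Bahturin and Goze \cite{BG} and by Kollross \cite{Ko}. Table \ref{examples} lists some of the spaces with $\nabla b\neq0$, up to coverings. The first three rows with $p=q=r=1$, together with the fourth row, give Cartan's hypersurfaces \cite{C2}.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|l}
$G/H$ & Multiplicities of $b$\\
\hline
$SO(p+q+r)/SO(p)SO(q)SO(r)$ & $qr,\ pr,\ pq$\\
$SU(p+q+r)/S(U(p)U(q)U(r))$ & $2qr,\ 2pr,\ 2pq$\\
$Sp(p+q+r)/Sp(p)Sp(q)Sp(r)$ & $4qr,\ 4pr,\ 4pq$\\
$F_4/Spin(8)$ & $8,\ 8,\ 8$\\
$F^4/\operatorname{diag}F$, \ $F$ compact simple & $\dim F,\ \dim F,\ \dim F$
\end{tabular}
\vspace{0.3cm}
\caption{Some models with a non-parallel Codazzi tensor.}\label{examples}
\end{table}

\subsection{The brackets are parallel}\label{S42}

Let $(M,g,b)$ be as in Theorem \ref{ThC}, with eigenvalues $\al,\be,\ga$. By Proposition \ref{horizontal}, for $W\in V_\al$ the operator $A_W$ annihilates $V_\al$, maps $V_\be$ to $V_\ga$ and maps $V_\ga$ to $V_\be$. Put
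\[
N_\al=\{X\in V_\al: P(X,\cdot,\cdot)=0\}.
\]

\begin{prop}\label{parallel}
We have $\bn P=0$, and hence $\bn A=0$ and $\bn B_\m=0$. The distributions $N_\al$ are parallel for the Levi-Civita connection.
\end{prop}

\begin{proof}
Since $\bn$ preserves the eigenbundles, it suffices to compute $(\bn_WP)(X,Y,Z)$ for $X\in V_\al$, $Y\in V_\be$, $Z\in V_\ga$. There are only three eigenvalues, so by symmetry we may assume $W\in V_\al$. Then $A_WX=0$, $A_WY\in V_\ga$ and $A_WZ\in V_\be$, so
\[
(\bn_WP)(X,Y,Z)=(\nabla_WP)(X,Y,Z).
\]
By Proposition \ref{selection}, $R(W,Y,X,Z)=0$. Hence \eqref{ricci} gives
\[
(\nabla_WP)(X,Y,Z)=(\nabla_YP)(W,X,Z)=-P(A_YW,X,Z)-P(W,A_YX,Z).
\]
Both terms vanish because $A_YW$ and $A_YX$ lie in $V_\ga$. This proves $\bn P=0$.

It follows that $N_\al$ is a $\bn$-parallel subbundle. By \eqref{conn}, every $A_U$ annihilates $N_\al$, so $N_\al$ is also $\nabla$-parallel.
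\end{proof}

By the de Rham theorem, the three distributions $N_\al$ split off as the factors $M_1,M_2,M_3$. Since $\nabla_Xb=0$ for $X\in N_\al$, the tensor $b$ respects this product. Passing to the remaining factor, we assume from now on that all $N_\al$ are zero.

The next step follows a familiar pattern for connections with parallel torsion, cf.\ \cite{CS}: the torsion determines the curvature.

\begin{prop}\label{vertical}
We have $B_\h(V_\al,V_\be)=0$ for $\al\ne\be$, and $\bn B_\h=0$.
\end{prop}

\begin{proof}
Since $\bn A=0$, the curvatures of the two connections are related by
\begin{equation}\label{gauss}
B_\h(X,Y)=-R(X,Y)+[A_X,A_Y]-A_{B_\m(X,Y)} .
\end{equation}
The left side preserves every eigenspace. Let $X\in V_\al$ and $Y\in V_\be$ with $\al\neq\be$. By Propositions \ref{horizontal} and \ref{selection}, each term on the right annihilates $V_\ga$, maps $V_\al$ to $V_\be$ and maps $V_\be$ to $V_\al$. Hence $B_\h(X,Y)=0$.

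Now let $X,X'\in V_\al$. Then $B_\m(X,X')=0$, and $R(X,X')$ annihilates $V_\be\oplus V_\ga$ by Proposition \ref{selection}. So \eqref{gauss} gives $B_\h(X,X')=[A_X,A_{X'}]$ on $V_\be\oplus V_\ga$. As $A$ is parallel, the endomorphism $U=(\bn_WB_\h)(X,X')$ vanishes on $V_\be\oplus V_\ga$.

The values of $B_\h$ lie in the $\bn$-parallel bundle of endomorphisms that preserve the eigenspaces and annihilate $P$. Therefore $U$ lies in this bundle too. It follows that $P(UX'',Y,Z)=0$ for all $X''\in V_\al$, $Y\in V_\be$, $Z\in V_\ga$. Thus $UX''\in N_\al=0$, and $U=0$.
\end{proof}

\subsection{The Lie algebra}\label{S43}

Fix a point $o$. Let $\m=T_oM=\m_1\oplus\m_2\oplus\m_3$ be the decomposition into the eigenspaces of $\la_1,\la_2,\la_3$, and let $\h\subset\so(\m)$ be the span of the values of $B_\h$. Both brackets are parallel, so they are $\h$-invariant and $\h$ is a subalgebra. By Nomizu's construction \cite{N}, the Bianchi identities make $\g=\h\oplus\m$ a Lie algebra, with
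\[
[U,X]=UX,\qquad [X,Y]=B_\h(X,Y)+B_\m(X,Y)\qquad(U\in\h,\ X,Y\in\m).
\]
It is $\Z_2\times\Z_2$-graded by Propositions \ref{horizontal} and \ref{vertical}.

Define an $\h$-invariant inner product $Q$ on $\m$ by the first formula in \eqref{model}. By \eqref{sigma}, $Q(B_\m(X,Y),Z)=\sigma(X,Y,Z)$ is totally skew.

\begin{prop}\label{compact}
The Lie algebra $\g$ is compact and semisimple. The form $Q$ extends to an $\ad$-invariant inner product on $\g$ for which the grading is orthogonal.
\end{prop}

\begin{proof}
The summands of the grading are orthogonal for the Killing form $\kappa$. On $\h$ it is negative definite, since $\h$ acts on $\m$ faithfully by skew operators.

The subalgebra $\h\oplus\m_1$ acts on $\m_2\oplus\m_3$ by $Q$-skew operators. Denote this representation by $\rho$. It is injective on $\m_1$, because the kernels $N_\al$ are zero. Let $0\ne X\in\m_1$. The map $\rho$ identifies $(\ad X)^2|_{\m_1}$ with the restriction of $(\ad\rho(X))^2$ to an invariant subspace of $\so(\m_2\oplus\m_3)$. Hence $\tr(\ad X)^2|_{\m_1}\le0$. As $\ad X$ maps $\h$ to $\m_1$ and $\m_1$ to $\h$, the trace of $(\ad X)^2$ on $\h$ is the same. Therefore
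\[
\kappa(X,X)=2\tr(\ad X)^2|_{\m_1}+\tr\rho(X)^2<0 .
\]
The same argument applies to $\m_2$ and $\m_3$. So $\kappa$ is negative definite, which proves the first claim.

Write $-\kappa|_\m=Q(\Phi\,\cdot,\cdot)$. The operator $\Phi$ is positive, commutes with $\h$ and preserves each $\m_i$. Let $\m^t$ be its eigenspace with eigenvalue $t>0$. The form $\sigma(X,Y,\Phi Z)=-\kappa([X,Y],Z)$ is totally skew, so $\sigma$ vanishes on eigenvectors of $\Phi$ unless all three have the same eigenvalue. Moreover, $\kappa(U,[X,Y])=\kappa(UX,Y)=0$ for $U\in\h$, $X\in\m^t$, $Y\in\m^u$ and $t\neq u$. Thus $[\m^t,\m^u]=0$ for $t\ne u$, and $B_\m(\m^t,\m^t)\subset\m^t$.

It follows that the subspaces $\g^t=B_\h(\m^t,\m^t)\oplus\m^t$ are commuting graded ideals that span $\g$. Since $\g$ is semisimple, it is their $\kappa$-orthogonal direct sum. The required extension of $Q$ is $-t^{-1}\kappa$ on $\g^t$.
\end{proof}

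\begin{proof}[Proof of Theorem \ref{ThC}]
The converse statement is Proposition \ref{models}, because a product of Codazzi tensors is a Codazzi tensor.

For the direct statement, split off $M_1,M_2,M_3$ as in Subsection \ref{S42}. Proposition \ref{compact} associates a model $G/H$ of the form \eqref{model} with the remaining factor. The connection $\bn$ and the canonical connection of $G/H$ both have parallel torsion and curvature, and these tensors agree at the base points. By \cite[Chapter VI, \S7]{KN}, the identity map of $\m$ is therefore the differential of a local affine isomorphism. The tensors $g$ and $b$ are parallel on both sides and agree at the base points, so they correspond under this isomorphism.

If $M$ is complete and simply connected, the de Rham splitting is global. Both connections are metric on complete manifolds, hence complete, and $G/H$ is simply connected. By the same reference, the affine isomorphism is then global.
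\end{proof}

\begin{rk}\rm
Theorem \ref{ThC} has no direct analogue for four eigenvalues. The inhomogeneous isoparametric hypersurfaces of Ferus, Karcher and M\"unzner \cite{FKM} have shape operators $b$ with four constant eigenvalues. The pair $(g,b)$ determines the immersion, so it is not locally homogeneous. Yet all $N_\al$ vanish: otherwise \eqref{K} and the Gauss equation would give $1+\al\be=0$ for three different values of $\be$. We do not classify Codazzi tensors with four or more constant eigenvalues. Theorems \ref{ThA} and \ref{ThB} hold for any number of them.
\end{rk}

\begin{thebibliography}{FKM}

\bibitem[AB]{AB} I.~Aberaouze, M.~Boucetta, \emph{Left invariant Riemannian metrics with harmonic curvature are Ricci-parallel in solvable Lie groups and Lie groups of dimension $\le6$}, J. Geom. Phys. \textbf{177} (2022).

\bibitem[BG]{BG} Yu.~Bahturin, M.~Goze, \emph{$\Z_2\times\Z_2$-symmetric spaces}, Pacific J. Math. \textbf{236} (2008), 1--21.

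\bibitem[BE]{BE} M.~Berger, D.~Ebin, \emph{Some decompositions of the space of symmetric tensors on a Riemannian manifold}, J. Differential Geom. \textbf{3} (1969), 379--392.

\bibitem[B]{B} A.~Besse, \emph{Einstein manifolds}, Springer (1987).

\bibitem[C1]{C1} \'E.~Cartan, \emph{Familles de surfaces isoparam\'etriques dans les espaces \`a courbure constante}, Ann. Mat. Pura Appl. \textbf{17} (1938), 177--191.

\bibitem[C2]{C2} \'E.~Cartan, \emph{Sur des familles remarquables d'hypersurfaces isoparam\'etriques dans les espaces sph\'eriques}, Math. Z. \textbf{45} (1939), 335--367.

\bibitem[CS]{CS} R.~Cleyton, A.~Swann, \emph{Einstein metrics via intrinsic or parallel torsion}, Math. Z. \textbf{247} (2004), 513--528.

\bibitem[DA]{DA} J.~E.~D'Atri, \emph{Codazzi tensors and harmonic curvature for left invariant metrics}, Geom. Dedicata \textbf{19} (1985), 229--236.

\bibitem[De]{De} A.~Derdzi\'nski, \emph{Classification of certain compact Riemannian manifolds with harmonic curvature and non-parallel Ricci tensor}, Math. Z. \textbf{172} (1980), 273--280.

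\bibitem[DS]{DS} A.~Derdzi\'nski, C.-L.~Shen, \emph{Codazzi tensor fields, curvature and Pontryagin forms}, Proc. London Math. Soc. (3) \textbf{47} (1983), 15--26.

\bibitem[DT]{DT} A.~Derdzinski, I.~Terek, \emph{Codazzi tensor fields in reductive homogeneous spaces}, Results Math. \textbf{79} (2024).

\bibitem[FKM]{FKM} D.~Ferus, H.~Karcher, H.-F.~M\"unzner, \emph{Cliffordalgebren und neue isoparametrische Hyperfl\"achen}, Math. Z. \textbf{177} (1981), 479--502.

\bibitem[Gr]{Gr} A.~Gray, \emph{Einstein-like manifolds which are not Einstein}, Geom. Dedicata \textbf{7} (1978), 259--280.

\bibitem[KN]{KN} S.~Kobayashi, K.~Nomizu, \emph{Foundations of differential geometry}, Vols. I, II, Interscience (1963, 1969).

\bibitem[Ko]{Ko} A.~Kollross, \emph{Exceptional $\Z_2\times\Z_2$-symmetric spaces}, Pacific J. Math. \textbf{242} (2009), 113--130.

\bibitem[KW]{KW} B.~Kruglikov, H.~Winther, \emph{Submaximally symmetric quaternion Hermitian structures}, arXiv:1812.11229.

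\bibitem[N]{N} K.~Nomizu, \emph{Invariant affine connections on homogeneous spaces}, Amer. J. Math. \textbf{76} (1954), 33--65.

\bibitem[PS]{PS} F.~Podest\`a, A.~Spiro, \emph{Four-dimensional Einstein-like manifolds and curvature homogeneity}, Geom. Dedicata \textbf{54} (1995), 225--243.

\bibitem[T]{T} H.~Takagi, \emph{Conformally flat Riemannian manifolds admitting a transitive group of isometries}, T\^ohoku Math. J. \textbf{27} (1975), 103--110.

\bibitem[TV]{TV} F.~Tricerri, L.~Vanhecke, \emph{Curvature homogeneous Riemannian manifolds}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{22} (1989), 535--554.

\end{thebibliography}

\end{document}
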